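\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}

\newcommand{\ca}{\textsc{ca}}
\newcommand{\sft}{\textsc{sft}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Neigh}{\mathcal{N}}
\newcommand{\Lang}{\mathcal{L}}
\newcommand{\exampleqed}{\hfill$\circ$\par}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\title{Characteristic measures and self-doubling of subshifts over groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
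We study the measures preserved by cellular automata on subshifts over
countable groups. A measure is characteristic if every reversible
cellular automaton on the subshift preserves it. We call a subshift
self-doubling if it is conjugate to two disjoint copies of itself; such
a subshift has no characteristic measure. We prove that every group
which is not locally virtually cyclic carries a self-doubling subshift.
Over the remaining groups, each subshift has a measure preserved by all
its surjective cellular automata, reversible or not. This settles the
characteristic measure problem of Frisch and Tamuz for every countable
group. We also construct a self-doubling shift of finite type in
dimension three.
\end{abstract}

\section{Introduction}

A cellular automaton (briefly, \ca) rewrites all the sites of a
configuration at once, by a single rule that inspects finitely many
nearby sites. The sites are the elements of a group, and the
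configurations are often confined to a subshift. One subshift can carry
a very large collection of \ca, and it is natural to look for a
structure that all of them must respect.

The classical instance is the balance theorem of \citet{hed69}: every
surjective \ca\ on a one-dimensional full shift preserves the uniform
measure. \citet{cp74} extended it to irreducible shifts of finite type,
with the measure of maximal entropy in place of the uniform one.
\citet{ckt17} proved that reversible \ca\ on full shifts are balanced
whatever the group. A general subshift has no distinguished uniform
measure, but one can still ask whether some measure is preserved by all
its reversible \ca. \citet{ft22} call such a measure
\emph{characteristic}. They asked whether every subshift on $\ZZ$ has
one, and raised the same problem for the other countable groups.

The published answers cover special classes. \citet{ft22} treat
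subshifts whose number of patterns on a disk is subexponential in the
radius, which on $\ZZ$ means zero entropy. \citet{ck23} treat language
stable subshifts on $\ZZ$, and further classes are given by \citet{ckp}
and \citet{cckp26}. In the opposite direction, \citet{fsz24} construct
minimal flows without characteristic measures for all countably infinite
groups. Their construction uses a Cantor set of states, and does not
give subshifts with finitely many states.

In this paper we determine the groups over which characteristic measures
always exist. First, we show that over a locally virtually cyclic group
each subshift has a measure preserved by all its \emph{surjective} \ca.
On $\ZZ$ the measure can be taken of maximal entropy, so that the
theorems of Hedlund and of Coven and Paul have a counterpart for every
subshift (Theorem~\ref{thm:Z}). Next, we introduce \emph{self-doubling},
an obstruction to characteristic measures, and show that it already
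occurs among the shifts of finite type on $\ZZ^3$
(Theorem~\ref{thm:sft}). Finally, we prove that every group which is not
locally virtually cyclic has a self-doubling subshift, which completes
the classification (Theorem~\ref{thm:main}). This includes groups with
no useful subgroup or quotient to work with, such as arbitrary infinite
finitely generated torsion groups.

Our proof of Theorem~\ref{thm:Z} resembles the method used by \citet{ckt17} for
post-surjective \ca: lift through the automaton at the price of a bounded
margin, then count on a finite model where the margin is negligible. We
lift measures instead of patterns, and we count with Shannon capacity.
The counterexamples are built so that the margin is never negligible.
Several ideas are borrowed. The choice of scales where a sublinear
function almost stops growing comes from \citet{ft22}, and
Lemma~\ref{lem:close} is a form of the uniqueness of the
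capacity-achieving output distribution \citep{kem74}. A commuting
paradoxical action is also the obstruction in \citet{fsz24}; ours is made
of prefix exchanges, as in Thompson's group $V$ \citep{cfp96}. The proof
of Theorem~\ref{thm:sft} draws on the familiar H-tree layout and on the
folds of \citet{sta83}. The local lemma was used to build subshifts on
general groups by \citet{abt19} and \citet{ber19}.

\section{Background}

All groups are countable. Let $\GG$ be a group and $S$ a finite set. The
space $S^\GG$ of \emph{configurations} has the product topology, and the
\emph{translation} by $g$ is given by $\sigma_g(c)(x)=c(gx)$. A
\emph{subshift} is a nonempty closed set $X\subseteq S^\GG$ invariant
under translations. It is a \emph{shift of finite type} (briefly, \sft)
if it is defined by forbidding finitely many finite patterns. Two
subshifts are \emph{conjugate} if some homeomorphism between them
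commutes with translations.

A \emph{cellular automaton} on $X$ is a continuous map $F:X\to X$ that
commutes with translations. Equivalently, $F(c)(g)$ is a fixed function
of the restriction of $\sigma_g(c)$ to a finite \emph{neighborhood}
$\Neigh\subseteq\GG$. A bijective \ca\ is called \emph{reversible}.

When $\GG$ is finitely generated, we fix a finite symmetric set of
generators. We write $\|g\|$ for word length, $d(g,h)=\|g^{-1}h\|$ for
distance, and $D_r=\{g:\|g\|\le r\}$. We denote by $\Lang_n$ the set of
restrictions to $D_n$ of the configurations of $X$. A \ca\ has
\emph{radius} $r$ if $D_r$ is a neighborhood for it. In that case
$c|_{D_{n+r}}$ determines $F(c)|_{D_n}$.

A group is \emph{virtually cyclic} if it has a cyclic subgroup of finite
index, and \emph{locally virtually cyclic} if all its finitely generated
subgroups are virtually cyclic. We need the theorem of \citet{gro81} in
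the form given by \citet{dw84}: if there are $C$ and $q$ such that
$|D_r|\le Cr^q$ for infinitely many $r$, then $\GG$ is virtually
nilpotent.

\begin{proposition}\label{prop:growth}
Let $\GG$ be finitely generated and not virtually cyclic. Then $\GG$
contains $\ZZ^2$, or $|D_r|>r^{12}$ for all large $r$.
\end{proposition}

\begin{proof}
If the second alternative fails, $\GG$ has a torsion-free nilpotent
subgroup $N$ of finite index. Take $z\neq1$ in the center of $N$. The
group $N/\langle z\rangle$ is infinite, finitely generated and nilpotent,
so it has an element of infinite order. A lift of this element generates
$\ZZ^2$ together with $z$.
\end{proof}

By a \emph{measure} we mean a Borel probability measure. The measures on
$X$ form a weak* compact convex set, and $F\mu$ is the image of $\mu$
under $F$. Every measure on the image of a continuous map between compact
metric spaces is the image of some measure. For finitely generated $\GG$,
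let $H_n(\mu)$ be the Shannon entropy of the marginal of $\mu$ on $D_n$,
with natural logarithms. Let $\|\mu-\nu\|_n$ be the $\ell^1$ distance
between two such marginals.

For $\GG=\ZZ$ we use the following standard facts \citep{wal82}. The
entropy of a translation-invariant measure is
$h(\mu)=\inf_n H_n(\mu)/(2n+1)$, and $h(F\mu)\le h(\mu)$ for every
\ca\ $F$. The maximum of $h(\mu)$ is
$h(X)=\lim_n(\log|\Lang_n|)/(2n+1)$. The \emph{measures of maximal
entropy}, which attain it, form a nonempty compact convex set.

We also use two tools from \citet{as16}. If $Y$ is a sum of independent
$\{0,1\}$-valued variables, with mean $m$, then for every positive
integer $M$
\begin{equation}\label{eq:tails}
\Pr(Y\ge M)\le m^M \qquad\text{and}\qquad \Pr(Y\le m/2)\le e^{-m/8}.
\end{equation}
The second tool is the \emph{Lov\'asz local lemma}. Consider countably
many independent variables, each with finitely many values, and a
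countable family of events. Suppose that each event is determined by at
most $\alpha$ variables, each variable is used by at most $\beta$ events,
and each event has probability at most $1/(e\alpha\beta)$. Then some
assignment of values avoids all the events. The countable case follows
from the finite one by compactness.

\section{Characteristic measures}

\begin{definition}
A measure $\mu$ on a subshift $X$ is \emph{characteristic} if $F\mu=\mu$
for every reversible \ca\ $F$ on $X$.
\end{definition}

Invariance under translations is not part of the definition. Our positive
results will provide it, and our negative results will not assume it.

\begin{example}
The uniform measure on a full shift is characteristic, by
\citet[Theorem~3]{ckt17}. On the union of two full shifts with disjoint
sets of states of equal size, neither uniform measure is characteristic,
because a \ca\ exchanges the two parts. \exampleqed
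\end{example}

In general, then, we must choose a suitable mixture from a family of
measures. We choose it so that a sample reveals as much as possible about
the member it came from. Until Theorem~\ref{thm:Z}, the group is finitely
generated and $\Kcal$ is a nonempty compact convex set of measures on $X$.

\begin{definition}
An \emph{ensemble} is a finitely supported probability distribution $\pi$
on $\Kcal$. Its \emph{mean} is $\bar\pi=\sum_\mu\pi(\mu)\mu$. We put
\[
I_n(\pi)=H_n(\bar\pi)-\sum_\mu\pi(\mu)H_n(\mu),
\qquad C_n=\sup_\pi I_n(\pi),
\]
and call $C_n$ the \emph{capacity} of $\Kcal$ on $D_n$. A \ca\ $F$
\emph{covers} $\Kcal$ if every $\mu\in\Kcal$ equals $F\mu'$ for some
$\mu'\in\Kcal$.
\end{definition}

If $\mu$ is drawn from $\pi$ and then $c$ is drawn from $\mu$, then
$I_n(\pi)$ is the mutual information between $\mu$ and $c|_{D_n}$. Hence
$I_n(\pi)$ and $C_n$ are nonnegative and nondecreasing in $n$.

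\begin{lemma}\label{lem:lift}
Let $F$ have radius $r$ and cover $\Kcal$. For every ensemble $\pi$ there
is an ensemble $\pi'$ such that $F\bar\pi'=\bar\pi$ and
$I_{n+r}(\pi')\ge I_n(\pi)$ for all $n$.
\end{lemma}

\begin{proof}
For each $\mu$ in the support of $\pi$ choose $\mu'\in\Kcal$ with
$F\mu'=\mu$, and put $\pi'(\mu')=\pi(\mu)$. If $c$ has law $\mu'$, then
$F(c)$ has law $\mu$. As $F(c)|_{D_n}$ is a function of $c|_{D_{n+r}}$,
the claim follows from the data processing inequality.
\end{proof}

\begin{lemma}\label{lem:close}
If $I_n(\pi)$ and $I_n(\pi')$ are both at least $C_n-\varepsilon$, then
$\|\bar\pi-\bar\pi'\|_n\le\sqrt{8\varepsilon}$.
\end{lemma}

\begin{proof}
Let $\nu=(\bar\pi+\bar\pi')/2$. By definition,
\[
C_n\ \ge\ I_n\Bigl(\frac{\pi+\pi'}2\Bigr)
=\frac{I_n(\pi)+I_n(\pi')}2+J,
\qquad
J=H_n(\nu)-\frac{H_n(\bar\pi)+H_n(\bar\pi')}2 .
\]
So $J\le\varepsilon$. Now $J$ is the average of the relative entropies of
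$\bar\pi$ and $\bar\pi'$ with respect to $\nu$ on $D_n$. By Pinsker's
inequality, each of them is at least
$\frac12\|\bar\pi-\nu\|_n^2=\frac18\|\bar\pi-\bar\pi'\|_n^2$.
\end{proof}

\begin{proposition}\label{prop:capacity}
If $\liminf_n C_n/n=0$, then some $\mu\in\Kcal$ is preserved by every
\ca\ that covers $\Kcal$.
\end{proposition}

\begin{proof}
For every $r\ge1$ there is $n_r\ge r$ with $C_{n_r+r}\le C_{n_r}+1/r$,
since otherwise $\liminf_n C_n/n\ge1/r^2$. Choose an ensemble $\pi_r$
with $I_{n_r}(\pi_r)\ge C_{n_r}-1/r$. Let $\mu\in\Kcal$ be a limit point
of the sequence $(\bar\pi_r)$.

Let $F$ cover $\Kcal$, and take $r$ so large that $F$ has radius $r$. Let
$\pi_r'$ be the lift of $\pi_r$ given by Lemma~\ref{lem:lift}. Both
$I_{n_r+r}(\pi_r)$ and $I_{n_r+r}(\pi_r')$ are at least
$I_{n_r}(\pi_r)\ge C_{n_r+r}-2/r$. By Lemma~\ref{lem:close},
\[
\|F\bar\pi_r-\bar\pi_r\|_{n_r}
=\|F\bar\pi_r-F\bar\pi'_r\|_{n_r}
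\le\|\bar\pi_r-\bar\pi'_r\|_{n_r+r}\le 4/\sqrt r .
\]
Since $n_r\to\infty$, we get $F\mu=\mu$.
\end{proof}

\begin{example}
Let $\Kcal$ consist of all measures on $X$. Every surjective \ca\ covers
$\Kcal$, and $C_n\le\log|\Lang_n|$. We recover the growth criterion of
\citet{ft22}, now for all surjective \ca. \exampleqed
\end{example}

On $\ZZ$, a smaller family removes every hypothesis on the subshift.

\begin{theorem}\label{thm:Z}
Every subshift on $\ZZ$ has a measure of maximal entropy that is
preserved by all its surjective cellular automata.
\end{theorem}

\begin{proof}
Let $\Kcal$ be the set of measures of maximal entropy. Every
$\mu\in\Kcal$ satisfies $H_n(\mu)\ge(2n+1)h(X)$, so
\[
C_n\le\log|\Lang_n|-(2n+1)h(X)=o(n).
\]
Let $F$ be surjective and $\mu\in\Kcal$. Choose a measure $\nu$ with
$F\nu=\mu$, and let $\mu'$ be a limit point of the averages
$\frac1N\sum_{i<N}\sigma_i\nu$. Then $\mu'$ is translation-invariant and
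$F\mu'=\mu$. Hence $h(\mu')\ge h(\mu)$, that is, $\mu'\in\Kcal$. So $F$
covers $\Kcal$, and Proposition~\ref{prop:capacity} applies.
\end{proof}

\begin{corollary}\label{cor:lvc}
Every subshift on a locally virtually cyclic group has a
translation-invariant measure that is preserved by all its surjective
\ca.
\end{corollary}

\begin{proof}
If $\GG$ is finite, the uniform measure on $X$ will do. Suppose next that
$t$ generates an infinite subgroup of finite index, and write
$\GG=\bigsqcup_{j\in J}\langle t\rangle j$. Reading $c$ as the sequence
$n\mapsto(c(t^nj))_{j\in J}$ turns $X$ into a subshift on $\ZZ$, and every
\ca\ on $X$ into a \ca\ on that subshift. Theorem~\ref{thm:Z} gives a
measure $\nu$ preserved by $\sigma_t$ and by all surjective \ca. The
measure $\nu$ has finitely many translates, each preserved by all
surjective \ca, and we take their average.

In general, $\GG$ is an increasing union of virtually cyclic groups
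$\GG_k$. The restrictions to $\GG_k$ of the elements of $X$ form a
subshift $X_k$. Choose a measure on $X_k$ as above, and lift it to a
measure $\mu_k$ on $X$. A surjective \ca\ $F$ on $X$ with neighborhood in
$\GG_k$ induces a surjective \ca\ on $X_k$. Therefore, given $F$ and
$g\in\GG$, the measures $F\mu_k$, $\sigma_g\mu_k$ and $\mu_k$ have the
same marginal on $\GG_k$ for all large $k$. Any limit point of $(\mu_k)$
is as required.
\end{proof}

\section{Self-doubling}

Proposition~\ref{prop:capacity} tells us what a counterexample must do:
its disks have to reveal information at least linearly in their radius.
We achieve this by storing one infinite stack of bits everywhere in the
group.

\begin{definition}
A subshift is \emph{self-doubling} if it is the disjoint union of two
subshifts, each conjugate to it.
\end{definition}

\begin{proposition}\label{prop:nomeasure}
A self-doubling subshift has no characteristic measure.
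\end{proposition}

\begin{proof}
Write $X=X_0\sqcup X_1$ as in the definition. As $X_1$ is conjugate to
$X$, it splits in turn as $X_{10}\sqcup X_{11}$. These four subshifts are
clopen in $X$ and conjugate to each other. If $\phi:Y\to Z$ is a
conjugacy between disjoint clopen subshifts of $X$, then the map equal to
$\phi$ on $Y$, to $\phi^{-1}$ on $Z$, and to the identity elsewhere is a
reversible \ca. So a characteristic measure gives each of $X_1$, $X_{10}$
and $X_{11}$ the same mass $m$ as $X_0$. Then $2m=1$ and $2m=m$, which is
absurd.
\end{proof}

The stack is held by the following structure.

\begin{definition}
A \emph{ladder} on $\GG$ consists of disjoint sets $V_0,V_1,\ldots$ of
\emph{nodes}, a position $[u]\in\GG$ for each node $u$, and a set of
\emph{links} $u\to v$, each going from some $V_n$ to $V_{n+1}$, such that:
\begin{enumerate}
\item each site holds exactly one node of $V_0$, and the number of nodes
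per site is bounded;
\item each node has an outgoing link, and each node outside $V_0$ has an
incoming link;
\item the displacements $[u]^{-1}[v]$ of the links form a finite set.
\end{enumerate}
\end{definition}

If a subgroup of $\GG$ has a ladder, so does $\GG$: place a copy on each
left coset.

\begin{proposition}\label{prop:ladder}
A group with a ladder has a self-doubling subshift.
\end{proposition}

\begin{proof}
Number the nodes at each site, giving the number $0$ to the node of $V_0$,
which we call the \emph{top node}. For
$\omega\in\{0,1\}^{\mathbb N}$, write the bit $\omega_n$ on every node of
$V_n$. Let $c_\omega(g)$ list the nodes at $g$ with their bits and their
incoming and outgoing links, a link being recorded by its displacement
and the number of its other end. Only finitely many states occur. Let $X$
be the closure of the set of all translates of all the $c_\omega$.

We define three local rules, which change only the bits. Under $P$, each
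node copies the bit at the other end of its first outgoing link. Under
$Q_a$, where $a\in\{0,1\}$, each top node takes the bit $a$, and each
other node copies the bit at the other end of its first incoming link.
Then $P(c_{a\omega})=c_\omega$ and $Q_a(c_\omega)=c_{a\omega}$, so $P$
and $Q_a$ are \ca\ on $X$. All top nodes of a configuration $c\in X$
carry the same bit $\operatorname{top}(c)$, and
\begin{equation}\label{eq:stack}
\operatorname{top}(Q_a(c))=a,\qquad P(Q_a(c))=c,\qquad
Q_{\operatorname{top}(c)}(P(c))=c .
\end{equation}
Indeed, these are closed conditions which hold on a dense subset of $X$.
By~\eqref{eq:stack}, $Q_a$ is a conjugacy from $X$ onto
$\{c\in X:\operatorname{top}(c)=a\}$.
\end{proof}

Nothing in this construction checks locally that two nodes of $V_n$ agree.
To obtain an \sft\ we must connect them.

\begin{definition}
A ladder on a finitely generated group is \emph{coherent} if each $V_n$ is
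the vertex set of a graph, $V_0$ being the Cayley graph, and there is $R$
with the following properties.
\begin{enumerate}
\item The positions of adjacent nodes are at distance at most $R$.
\item Let $u,u'$ be equal or adjacent. If $u\to v$ and $u'\to v'$, or if
$v\to u$ and $v'\to u'$, then $v$ and $v'$ are joined by a path with at
most $R$ edges.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:coherent}
A finitely generated group with a coherent ladder has a self-doubling
\sft.
\end{proposition}

\begin{proof}
Encode the edges along with the links. Keeping the same bounds on the
number of nodes and on the displacements, let $X$ consist of \emph{all}
configurations that consistently encode nodes, bits, links and edges,
with one top node per site, and satisfy these conditions:
\begin{enumerate}
\item[(a)] top nodes at neighboring sites are adjacent, and no top node is
adjacent to a non-top node;
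\item[(b)] each node has an outgoing link, and it has an incoming link
exactly when it is not a top node;
\item[(c)] the second property of coherence holds, with the given $R$;
\item[(d)] adjacent nodes carry the same bit.
\end{enumerate}
Each condition concerns a bounded neighborhood and the $c_\omega$ satisfy
them all, so $X$ is an \sft.

Define $P$ and $Q_a$ as before. They do not affect (a)--(c). By (c) and
(d), two adjacent nodes copy equal bits under $P$. The same holds under
$Q_a$ for adjacent non-top nodes, while by (a) a top node is adjacent only
to top nodes. So $P$ and $Q_a$ preserve $X$. By (a) and (d), all top nodes
carry the same bit. Finally, (c) with $u=u'$ shows that the targets of the
links leaving a node carry a common bit, as do the sources of the links
entering it. This gives~\eqref{eq:stack}, and $X$ is self-doubling.
\end{proof}

\begin{theorem}\label{thm:sft}
There is a self-doubling shift of finite type on $\ZZ^3$. In particular,
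a shift of finite type need not have a characteristic measure.
\end{theorem}

\begin{proof}
We build a coherent ladder out of cubic grids whose mesh keeps doubling.
The grids are always in motion, so that no site is used too often.

Given nondecreasing sequences $a^1,a^2,a^3:\ZZ\to\ZZ$, we define a graph
called their \emph{scaffold}. For each direction $l\in\{1,2,3\}$, with
$i,j$ the other two directions, and each $(m_i,m_j)\in\ZZ^2$, take a
\emph{line}: a bi-infinite path with nodes indexed by $z\in\ZZ$. Node $z$
has coordinates $x_i=a^i(m_i)$, $x_j=a^j(m_j)$ and $x_l=z$. Each triple
$(m_1,m_2,m_3)$ determines three lines. We join their nodes at
$(a^1(m_1),a^2(m_2),a^3(m_3))$ pairwise by \emph{crossing edges}.

Put $w=(0,1,1)$, $\eta=(0,1,0)$, $\theta=(1,1,0)$, and
$\tau_i(m)=\eta_i+(-1)^m$. For each $h=1,2,4,\ldots$ we define a
\emph{stage} made of the following graphs.
\begin{itemize}
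\item For $t=0,\ldots,h-1$, \emph{sliding step} $t$ is the scaffold of
\[
a^i(m)=h(w_i+2m)+\tau_i(m)\,t .
\]
\item For $t=0,\ldots,h$, \emph{zipping step} $t$ is the scaffold of
\[
a^i(2m)=a^i(2m+1)=2h(w_i+2m)+\theta_i(h-t),
\]
with some extra edges. The lines now come in \emph{bundles} of four with
the same position. In each bundle of direction $l$, we join the four nodes
of index $z$ pairwise by \emph{rungs} whenever $z$ is within distance $2t$
of a value of $a^l$.
\end{itemize}
As $w+\eta+(1,1,1)=2w+\theta$, the sliding formula at $t=h$ agrees with
the zipping formula at $t=0$. The zipping formula at $t=h$ gives the first
sequences of the next stage, with each value repeated.

Let $V_0=\ZZ^3$, and let $V_1,V_2,\ldots$ be all these graphs in order.
Link each node of $V_0$ to the nodes of $V_1$ within distance $2$. Within
a stage, link each node to the node of the next step with the same line
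and index. At the end of a stage, link node $z$ of line $(m_i,m_j)$ to
node $z$ of line $(\lfloor m_i/2\rfloor,\lfloor m_j/2\rfloor)$, in the
same direction. Every node has the required links, and links and edges
have bounded displacement.

We next bound the number of nodes at a site $x$. Fix $l$, and consider a
node at $x$ in a sliding step. Writing $\tau_i=\tau_i(m_i)$, we have
$x_i\equiv hw_i+\tau_it\pmod{2h}$, and likewise for $j$. Modulo $2$ the
pairs $(\tau_i,w_i)$ for $i=1,2,3$ are $(1,0)$, $(0,1)$ and $(1,1)$, any
two of which are linearly independent. Hence
\[
\tau_jx_i-\tau_ix_j\equiv h\pmod{2h}.
\]
So $x$ and the parities of $m_i,m_j$ determine the power of two $h$. One
of $\tau_i,\tau_j$ is $\pm1$, so they also determine $t$, and then the
node. In a zipping step, the pairs $(\theta_i,w_i)$ are $(1,0)$, $(1,1)$
and $(0,1)$, and we get $\theta_jx_i-\theta_ix_j\equiv2h\pmod{4h}$. Again
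$h$ and $t$ are determined, and there are four nodes. Altogether $x$ holds
at most $1+3(4+4)$ nodes.

It remains to verify the second property of coherence. It holds between
$V_0$ and $V_1$, because $V_1$ is connected and periodic. Within a stage
the links are bijections, so it suffices to replace each edge of one step
by a bounded path in each neighboring step.
\begin{itemize}
\item The edges along the lines do not change.
\item Each $a^i(m)$ changes by at most $2$ per step, so a crossing edge
is replaced by a path of length at most $5$.
\item A rung of one zipping step is within three indices of a
corresponding rung of a neighboring zipping step. It is replaced by a
path of length at most $7$.
\item A rung of zipping step $0$ lies at a crossing, and its ends are
joined by at most four crossing edges, two for each of $m_i,m_j$. So it is
replaced by a path of length at most $20$ in the last sliding step.
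\end{itemize}
In the last zipping step, consecutive distinct values of $a^l$ are $4h$
apart, so there are rungs at every index. The links to the next stage
collapse the rungs and map the other edges onto the edges of the next
graph. The property therefore holds there too, and
Proposition~\ref{prop:coherent} applies.
\end{proof}

Making the configurations constant in the extra directions gives a
self-doubling \sft\ on $\ZZ^d$ for every $d\ge3$. In the plane we keep a
ladder, without the edges.

\begin{corollary}\label{cor:Z2}
The group $\ZZ^2$ has a ladder.
\end{corollary}

\begin{proof}
In $V_1,V_2,\ldots$ above, keep only the nodes of index $0$ on the lines of
direction $3$. Let $V_0=\ZZ^2$, and link it to the nodes of $V_1$ within
distance $2$.
\end{proof}

Our results do not decide the case of finite type in the plane. We expect
that there is too little room there to connect all the levels of a stack.

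\begin{conjecture}
Every \sft\ on $\ZZ^2$ has a characteristic measure.
\end{conjecture}

\section{Self-doubling on arbitrary groups}

The ladders of the previous section rely on coordinates. We now show that
fast growth can replace them, which leads to our main result.

\begin{theorem}\label{thm:main}
For a countable group $\GG$ the following are equivalent.
\begin{enumerate}
\item $\GG$ is locally virtually cyclic.
\item Every subshift on $\GG$ has a translation-invariant measure that is
preserved by all its surjective cellular automata.
\item Every subshift on $\GG$ has a characteristic measure.
\item No subshift on $\GG$ is self-doubling.
\end{enumerate}
\end{theorem}

What is still missing is the following statement.

\begin{proposition}\label{prop:fast}
If $\GG$ is finitely generated and $|D_r|>r^{12}$ for all large $r$, then
$\GG$ has a ladder.
\end{proposition}

Its proof requires some notation and two lemmas. The ladder will consist
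of paths that merge as they go, assembled from geodesic segments on larger
and larger scales. We choose the largest scale first, and make each scale
avoid all the larger ones except the nearest.

Put
\[
\rho=|D_1|,\quad r_k=\rho^k,\quad \delta_k=r_k^{-9},\quad
b=4\rho^9,\quad M=100,\quad M'=(b+1)M .
\]
Then $\rho\ge3$, $|D_k|\le r_k$ and $2k\le r_k$. Fix $k_0$ such that
\begin{equation}\label{eq:k0}
|D_{r_k}|>r_k^{12}\quad\text{and}\quad r_k\ge2000\,M'\rho^{11}
\qquad\text{for all }k\ge k_0-2 .
\end{equation}
For such $k$ there are $\ell_k\in\{1,\ldots,r_k\}$ and a set $\Sigma_k$ of
exactly $r_k^{11}$ elements of length $\ell_k$. For each $s\in\Sigma_k$
fix a geodesic $\gamma_{k,s}$ from $1$ to $s$. It has at most $2r_k$
vertices, and we identify it with its set of vertices. We call
$p\gamma_{k,s}$ a \emph{$k$-leg}, with \emph{foot} $p$, \emph{shape} $s$
and \emph{head} $ps$.

We use two families of test sets. For $m\ge k_0-1$, partition
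$\Sigma_{m-1}$ into blocks of size $r_m^5$. An \emph{$m$-window} is a set
$Cz$, where $C$ is one of these blocks and $z\in\gamma_{m,s}D_m$ for some
$s\in\Sigma_m$. Let $\Ecal_k$ be the family of all $m$-windows with
$k_0-1\le m\le k$. Its members have at most $r_k^5$ points, and
\[
|\Ecal_k|\le k\cdot r_k^{11}\cdot r_k^{11}\cdot2r_k^2\le r_k^{25}.
\]

For $E\in\Ecal_k$, let $\lambda_{k,E}(q)$ be the fraction of the $k$-legs
with head $q$ that meet $E$. At most $2r_k^6$ legs of a given shape meet
$E$. Hence $\sum_q\lambda_{k,E}(q)\le2r_k^6$, and the support of
$\lambda_{k,E}$ has at most $2r_k^{17}$ points. List the support in
nonincreasing order of $\lambda_{k,E}$, and cut the list into consecutive
pieces $T_0,T_1,\ldots$ of $r_k^8$ points, the last one possibly shorter.
The maximum over $T_i$ is at most the average over $T_{i-1}$, so
\begin{equation}\label{eq:light}
\sum_{i\ge1}\max_{T_i}\lambda_{k,E}\le2r_k^{-2}.
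\end{equation}
Let $\Tcal_{k+1}$ be the family of all these pieces, for all
$E\in\Ecal_k$. Then $|\Tcal_{k+1}|\le2r_k^{42}$.

Now fix $K>k_0$. We construct in turn $P_{K+1},P_K,\ldots,P_{k_0}$. For
$k\le K$, the family $P_k$ consists of $k$-legs, with repetitions allowed,
and $W_k$ is their union. The family $P_{K+1}$ is just a set of points,
regarded as feet, and $W_k=\emptyset$ for $k>K$. We write $\nu_k(A)$ for
the number of members of $P_k$ with foot in $A$.

A $k$-leg is \emph{clear} if its distance from $W_j$ exceeds $k$ for every
$j\ge k+2$. A point $p$ is \emph{$k$-good} if at least three quarters of
the $k$-legs with foot $p$ are clear. Let $O_k(p)$ be the set of those
heads of clear $k$-legs with foot $p$ that are $(k+1)$-good. These notions
depend only on the families $P_j$ with $j\ge k+2$. We require the
following, the first two conditions only for $k\le K$.
\begin{enumerate}
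\item[(A$_k$)] Each member of $P_k$ is clear, and its head is the foot of
a member of $P_{k+1}$.
\item[(B$_k$)] At most $M'$ members of $P_k$ meet $gE$, for all $g\in\GG$
and $E\in\Ecal_k$.
\item[(C$_k$)] $\nu_k(gT)\le M$ for all $g\in\GG$ and $T\in\Tcal_k$.
\item[(D$_k$)] $\nu_k(O_{k-1}(p))\ge\delta_kr_{k-1}^{11}/4$ for every
$(k-1)$-good point $p$.
\end{enumerate}

\begin{lemma}\label{lem:good}
Let $m\ge k_0-1$, and assume \textup{(A$_j$)} and \textup{(B$_j$)} for
$m+2\le j\le K$. Then for every $x\in\GG$, at least three quarters of the
points of $x\Sigma_{m-1}$ are $m$-good.
\end{lemma}

\begin{proof}
Let $U=\bigcup_{j\ge m+2}W_j$ and let $Cz$ be an $m$-window. The set $xCz$
has diameter at most $2\ell_{m-1}+2\|z\|\le6r_m$. By (A$_j$), two sets
$W_j$ and $W_{j'}$ with $j'\ge j+2$ are more than $j$ apart. So at most
two indices $j\ge6r_m$, and at most $7r_m$ indices $j\ge m+2$ in all, have
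$W_j\cap xCz\ne\emptyset$. For each of them, at most $M'$ members of $P_j$
meet $xCz$. A geodesic has at most $7r_m$ points in this set. Therefore
\[
|U\cap xCz|\le49M'r_m^2 .
\]

Fix $s\in\Sigma_m$, and choose $p\in x\Sigma_{m-1}$ uniformly. The $m$-leg
with foot $p$ and shape $s$ fails to be clear only if $pz\in U$ for one of
the at most $2r_m^2$ elements $z$ of $\gamma_{m,s}D_m$. As the blocks have
$r_m^5$ points, this has probability at most
\[
2r_m^2\cdot49M'r_m^2\cdot r_m^{-5}\le1/16,
\]
by~\eqref{eq:k0}. Now average over $s$. By Markov's inequality, at most a
quarter of the points $p$ have more than a quarter of their legs not
clear.
\end{proof}

\begin{lemma}\label{lem:step}
Let $k_0\le k\le K+1$. If the required conditions hold at all levels above
$k$, then $P_k$ can be chosen so that they hold at level $k$.
\end{lemma}

\begin{proof}
Write $r=r_k$, and suppose first that $k\le K$. Give $b$ \emph{slots} to
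each member of $P_{k+1}$, located at its foot. By (C$_{k+1}$), at most
$bM\le r$ slots are located at any point. The slots act independently, and
each picks at most one leg. If $p$ is $k$-good and $q\in O_k(p)$, a slot
at $q$ picks the $k$-leg from $p$ to $q$ with probability
\begin{equation}\label{eq:pick}
\frac{\delta_k}{b\,\nu_{k+1}(O_k(p))}
\ \le\ \frac{4\delta_k}{b\,\delta_{k+1}r^{11}}\ =\ r^{-11},
\end{equation}
where we used (D$_{k+1}$). No other leg can be picked. There are $r^{11}$
legs with head $q$, so these probabilities have sum at most $1$. Let $P_k$
be the family of picked legs. Then (A$_k$) holds. Moreover, the expectation
of $\nu_k(\{p\})$ is exactly $\delta_k$ if $p$ is $k$-good, and $0$
otherwise.

We want to avoid three kinds of events. Each is about a sum of independent
indicators, one for each slot.
\begin{enumerate}
\item[(i)] For $g\in\GG$ and $E\in\Ecal_k$, with pieces $T_0,T_1,\ldots$:
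more than $M$ slots located outside $gT_0$ pick a leg that meets $gE$.
By~\eqref{eq:pick}, a slot at $q$ does so with probability at most
$\lambda_{k,E}(g^{-1}q)$. By (C$_{k+1}$) and~\eqref{eq:light}, the
expected number of such slots is at most $2bMr^{-2}\le1/r$.
\item[(ii)] For $g\in\GG$ and $T\in\Tcal_k$: $\nu_k(gT)>M$. The
expectation is at most $\delta_kr^8=1/r$.
\item[(iii)] For a $(k-1)$-good point $g$:
$\nu_k(O_{k-1}(g))<\delta_kr_{k-1}^{11}/4$. The set $O_{k-1}(g)$ consists
of $k$-good points. By Lemma~\ref{lem:good} with $m=k$, it contains at
least half of $g\Sigma_{k-1}$. So the expectation is at least
$\delta_kr_{k-1}^{11}/2=r^2/(2\rho^{11})\ge800\,r$.
\end{enumerate}
By~\eqref{eq:tails}, each of these events has probability at most
$r^{-100}$.

An event attached to $g$ is determined by the slots located in $gY$, where
$Y$ is the support of $\lambda_{k,E}$ in case (i), the set $T\Sigma_k$ in
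case (ii), and the set $\Sigma_{k-1}\Sigma_k$ in case (iii). In all cases
$|Y|\le r^{22}$. There are at most $r^{25}+2r^{42}+1\le r^{43}$ types of
event, and each type has one set $Y$. Hence each event uses at most
$r^{23}$ slots, and each slot is used by at most $r^{65}$ events. As
$e\,r^{88}r^{-100}<1$, the local lemma gives a choice that avoids them
all. Conditions (C$_k$) and (D$_k$) are then immediate. Condition (B$_k$)
follows from (i), because at most $bM$ slots are located in $gT_0$.

If $k=K+1$, all points are $k$-good. Give each point one slot, which puts
that point in $P_{K+1}$ with probability $\delta_{K+1}$. Only the events
(ii) and (iii) are needed, now with $Y=T$ and $Y=\Sigma_K$, and the same
estimates apply.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fast}]
Fix $K>k_0$, and obtain $P_{K+1},\ldots,P_{k_0}$ from
Lemma~\ref{lem:step}. Starting from each member of $P_{k_0}$, use (A$_k$)
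to concatenate it with members of $P_{k_0+1},\ldots,P_K$. All the resulting
paths have length $N=\ell_{k_0}+\cdots+\ell_K$, and they change level at
the same times. Let $A_0=\GG$, and for $0\le n\le N$ let $A_{n+1}$ be the
set of points that these paths occupy at time $n$.

By Lemma~\ref{lem:good}, every set $x\Sigma_{k_0-2}$ contains a
$(k_0-1)$-good point $p$. By (D$_{k_0}$), the set $p\Sigma_{k_0-1}$
contains a foot of $P_{k_0}$. So every point is within distance
$R=2r_{k_0}$ of $A_1$. Consequently,
\begin{equation}\label{eq:hausdorff}
A_n\subseteq A_{n+1}D_R\quad\text{and}\quad A_{n+1}\subseteq A_nD_R
\qquad\text{for }0\le n\le N .
\end{equation}
By (A$_k$), a given point lies in at most two of the sets $W_k$. It lies
on at most $M'$ legs of each of these levels by (B$_k$), and it occurs once
on each leg. The level and the place on the leg determine the time. Hence
each point belongs to at most $2M'+1$ of the sets $A_n$.

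Neither $R$ nor $M'$ depends on $K$, while $N\to\infty$ with $K$. By
compactness of the space of sequences of subsets of $\GG$, there is an
infinite sequence $A_0=\GG,A_1,\ldots$ that satisfies~\eqref{eq:hausdorff}
for all $n$ and has the same bound on multiplicities. Put
$V_n=\{n\}\times A_n$ and $[(n,g)]=g$, and link $(n,g)$ to $(n+1,g')$
whenever $d(g,g')\le R$. This is a ladder.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication from 1 to 2 is Corollary~\ref{cor:lvc}, the one from 2 to 3
is clear, and the one from 3 to 4 is Proposition~\ref{prop:nomeasure}.
Suppose that 1 fails, so that $\GG$ has a finitely generated subgroup that
is not virtually cyclic. By Proposition~\ref{prop:growth}, either
Corollary~\ref{cor:Z2} or Proposition~\ref{prop:fast} gives a ladder on a
subgroup of $\GG$, hence on $\GG$. By Proposition~\ref{prop:ladder}, 4
fails.
\end{proof}

\begin{corollary}
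A finitely generated group has a subshift without characteristic measures
if and only if it is not virtually cyclic. A countable torsion group has
one if and only if it is not locally finite.
\end{corollary}

\end{document}
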